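\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\T{\mathbb T}
\def\E{\mathbb E}\def\P{\mathcal P}\def\V{\mathcal V}\def\X{\mathcal X}
\def\D{\mathcal D}\def\G{\mathcal G}\def\Y{\mathbf Y}
\def\mes{\operatorname{mes}}\def\eps{\varepsilon}

\begin{document}
\title{Vinogradov's mean value theorem at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $k\ge3$ and $K=\frac12k(k+1)$. We show that Vinogradov's integral of degree $k$ satisfies $J_{K,k}(X)\ll X^K(\log X)^{1/4}$. Its analogue of degree two has order $X^3\log X$. The bound is drawn from an estimate for the measure of the set on which a Weyl sum is large, which also yields the conjectured order of magnitude for every other moment.
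\end{abstract}
\maketitle

\section{Introduction}
The correct exponent in Vinogradov's mean value theorem has been known for a decade, but the order of magnitude of the critical moment has not. In degree two this moment exceeds the diagonal contribution by a factor of order $\log X$. In higher degrees one expects no such factor. Our goal is to show that it is at most of order $(\log X)^{1/4}$.

Write $J_{s,k}(X)$ for the number of integral solutions of
$$x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j\quad(1\le j\le k)$$
with $1\le x_i,y_i\le X$, and put $K=\frac12k(k+1)$. The main conjecture in the subject was the estimate
\begin{equation}\label{1.1}
J_{s,k}(X)\ll X^\eps(X^s+X^{2s-K}).
\end{equation}
By multigrade efficient congruencing, Wooley \cite{W15} proved \eqref{1.1} for $s\ge k^2-k+1$, and came within a factor $X^{O(k)}$ of it for $s>\frac58k^2$. It was then proved in full by Wooley \cite{W16} for $k=3$ and by Bourgain, Demeter and Guth \cite{BDG} for $k\ge4$; see also \cite{W19}. The circle method removes the factor $X^\eps$ when $s>K$, and Schippa \cite{Sch} has made this factor explicit when $k=3$. The following theorem is proved in \S9.

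\begin{theorem}\label{t1}
Let $k\ge3$ and $X\ge2$. Then
$$J_{K,k}(X)\ll X^K(\log X)^{1/4}.$$
When $s\ne K$, one has $J_{s,k}(X)\ll X^s+X^{2s-K}$.
\end{theorem}

The hypothesis $k\ge3$ is necessary, since $J_{3,2}(X)\sim18\pi^{-2}X^3\log X$ (see \cite{BB}). We deduce Theorem \ref{t1} from a statement about large values. Let $\T=\R/\Z$ and $e(z)=e^{2\pi iz}$. For natural numbers $X$ and $\lambda>0$, put
$$f(\alpha;X)=\sum_{0\le n<X}e(\alpha_1n+\dots+\alpha_kn^k),$$
$$E(X,\lambda)=\{\alpha\in\T^k:|f(\alpha;X)|>\lambda X^{1/2}\},\qquad \phi(X,\lambda)=\lambda^{2K}\mes E(X,\lambda).$$

\begin{theorem}\label{t2}
Let $k\ge3$, $R>0$ and $2\le\lambda\le X^{1/2}$. Then $\phi(X,\lambda)\ll1$, and
$$\phi(X,\lambda)\ll_R\Bigl(\frac{(\log X)^{1/4}}{\log\lambda}\Bigr)^R+\bigl(\log(2X/\lambda^2)\bigr)^{-R}.$$
\end{theorem}

The first bound alone gives $J_{K,k}(X)\ll X^K\log X$. Its quadratic analogue, with arbitrary coefficients, is due to Deng, Fan, Guo, Guo and Luo \cite{DF}. The second bound, which is false when $k=2$, is the main point of this paper. We do not prove the expected estimate $J_{K,k}(X)\ll X^K$. Theorem \ref{t2} shows that it can fail only on account of values with $\log\lambda\le(\log X)^{1/4+\eps}$.

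We next describe the strategy, which does not use \eqref{1.1}. In \S\S3 and 4 we show that most large values are isolated $p$-adically, and deduce that $\phi\ll1$. As in \cite{W15}, successively fewer congruences are used to successively higher moduli. We apply them to level sets of square functions, in the spirit of \cite{GMW}, and add a form of Kaufman's projection argument \cite{Kau}.

If $\phi$ fails to decay, then for many primes $p$ near a small power $Q$ of $\lambda$, the large values lie on ``lines'' traced out by translation through multiples of $1/p$. Such a line lifts the coefficients of a polynomial to a higher modulus. We carry these lifts along long paths, and close the paths into cycles to obtain rational structure. This scheme is due to Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}, and was developed by Walsh \cite{Wal}, in work on local Fourier uniformity.

About $\log X/\log Q$ lifts must be carried at once. If each costs a constant factor, then one needs $\log Q\gg(\log X)^{1/2}$. Pilatte \cite{Pil}, extending conditional work of Walsh, passed this barrier in the Fourier uniformity problem by surrounding the set on which a lift exists with many buffer layers. Lemma \ref{l5.5} is an analogue of this phenomenon. In \S6 we sample the lifts with smooth weights, so that each costs only $O((\log Q)^{-2})$ in information. A similar quadratic gain occurs in \cite{Raz}. This is the source of the exponent $\frac14$. An entropy argument related to that of \cite{Tao} completes the rational structure in \S8, and \S7 shows that this structure is rare when $k\ge3$.

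\section{Notation and preliminary estimates}
We fix $k\ge3$. Implicit constants may depend on $k$, and the exponent in $X^{O(1)}$ depends on $k$ alone. The letter $c$ denotes a positive constant that may change from line to line, and $w_+=\max\{w,0\}$. Unmarked integrals are over $\T^k$.

We identify $\alpha$ with the polynomial $\alpha(x)=\alpha_1x+\dots+\alpha_kx^k$, and always discard constant terms. Write $T_a\alpha$ for $\alpha(x+a)$. For integers $d\ge1$ and $r$, write $\pi_{d,r}\alpha$ for $\alpha(dx+r)$. Then $\pi_{d,r}$ is a measure-preserving endomorphism of $\T^k$. Its kernel $H_{d,r}$ is generated by the polynomials $d^{-j}(x-r)^j$ and has order $d^K$. With $B_d=(d^{-1}\Z/\Z)^k$, one has $B_d\subseteq H_{d,r}\subseteq B_{d^k}$. When $p$ is prime, put
$$\Lambda_p=\{u\in\Z_p^k:p^{j-1}\mid u_j\ (1\le j\le k)\}.$$
This lattice is preserved by $T_a$ whenever $a\in p^{-1}\Z_p$.

\begin{lemma}\label{l2.1}
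Let $p>k$ be prime. If $u\in\Z_p^k\setminus\Lambda_p$, then the integers $t$ with $T_{t/p}u\in\Z_p^k$ lie in at most $k-1$ classes modulo $p$. If $h\notin B_p$, then $h\in H_{p,r}$ for at most $k-1$ classes $r$ modulo $p$.
\end{lemma}

\begin{proof}
The first condition gives $u'(t/p)\in\Z_p$. The second gives $h\in B_{p^k}$ and $ph'(r)\in\Z$. In each case a polynomial of degree less than $k$, with a coefficient outside $\Z_p$, takes a value in $\Z_p$. Clear denominators minimally and reduce modulo $p$.
\end{proof}

Given $X$ and $\lambda$, we abbreviate $E(X,\lambda)$ to $E$, and put
$$b_d(\alpha;r)=\frac d{\lambda X^{1/2}}\sum_{\substack{0\le n<X\\ n\equiv r\ (\mathrm{mod}\ d)}}e(\alpha(n)).$$
Thus $E=\{|b_1|>1\}$. For $0\le r<d\le X$, the sum here has modulus $|f(\pi_{d,r}\alpha;Y)|$, where $|Y-X/d|<1$. Suppose that $A\ge1$ satisfies
\begin{equation}\label{2.1}
\phi(Y,\lambda')\le A\quad(Y\le X,\ \lambda'>0).
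\end{equation}
The choice $A=X^K$ is always admissible. Then for $d\le X$ and $w>0$,
\begin{equation}\label{2.2}
\mes\{\alpha:|b_d(\alpha;r)|^2>w\}\le A\bigl(2d/(\lambda^2w)\bigr)^K.
\end{equation}

\section{The congruencing step}
Fix a prime $p>k$ and a natural number $S$, on which implicit constants may now depend. When $Z$ is a set of classes modulo $p$, put
$$G_0(\alpha;Z)=\Bigl|p^{-1}\sum_{\substack{0\le r<p\\ r\notin Z}}b_p(\alpha;r)\Bigr|^2,\qquad
G_s(\alpha;Z)=p^{-s}\sum_{\substack{0\le r<p^s\\ r\notin Z}}|b_{p^s}(\alpha;r)|^2\quad(s\ge1),$$
$$\Gamma_s(\alpha)=\min\{G_s(\alpha;Z):|Z|\le k(S-s)\}\quad(0\le s\le S).$$
Both $G_s$ and $\Gamma_s$ are non-decreasing in $s$. We say that $F\subseteq\T^k$ has \emph{profile} $\beta$ if $\beta(0)=0$ and, throughout $F$, one has
$$\Gamma_0\ge\tfrac14,\qquad \tfrac14p^{\beta(s)}\le\Gamma_s\le p^{\beta(s)}\quad(1\le s\le S).$$
Let $\mu_a(F)$ be the largest number of points of $F$ in a coset of any of the groups $H_{p^a,r}$.

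We shall use the following identities. Fix $\alpha$ and $1\le a\le s$. For $0\le r<p^s$ and $l$ modulo $p^a$, put
$$\hat b(r,l)=p^{-a}\sum_{0\le t<p^a}b_{p^{s+a}}(\alpha;r+p^st)e(lt/p^a).$$
When $h=p^{-s-a}P$ with $P\in\Z[x]$, Taylor's theorem and Parseval's identity give
\begin{equation}\label{3.1}
|b_{p^s}(\alpha+h;r)|=|\hat b(r,P'(r))|,\qquad p^{-s}\sum_{r\notin Z}\sum_l|\hat b(r,l)|^2=G_{s+a}(\alpha;Z).
\end{equation}

Now fix $a\le S/k$ and $r_0$, and put $H^s=H_{p^a,r_0}\cap B_{p^s}$. This group is generated by the polynomials $p^{-\min\{s,ja\}}(x-r_0)^j$. Let $d(s)$ be the number of $j\le k$ with $ja\ge s$.

\begin{lemma}\label{l3.1}
Let $F$ have profile $\beta$. For $1\le s\le ka$, each coset of $H^s$ contains $O(p^{d(s)(\beta(s)-\beta(s-1))})$ cosets of $H^{s-1}$ that meet $F$. Consequently
$$\mu_a(F)\ll p^{\beta(a)+\beta(2a)+\dots+\beta(ka)}.$$
\end{lemma}

\begin{proof}
Take $\alpha\in F$ in the given coset, and let $Z$ attain $\Gamma_s(\alpha)$. When $s=1$, orthogonality and Newton's identities modulo $p$ give
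$$\sum_{h\in B_p}G_0(\alpha+h;Z)^k\le k!\,G_1(\alpha;Z)^k,$$
which suffices.

Let $s\ge2$ and $d=d(s)$. Apply \eqref{3.1} with $(s-1,1)$ in place of $(s,a)$, and collect the $r$ into classes modulo $p$. We obtain weights $w(r,l)\ge0$ on $\mathbb F_p^2$, supported on $r\notin Z$ and of total mass $\Gamma_s(\alpha)$, such that
$$G_{s-1}(\alpha+h;Z\cup Z')=\sum_{r\notin Z'}w(r,P'(r))\quad(h=p^{-s}P\in H^s).$$
If $\alpha+h\in F$ and $|Z'|\le k$, then this sum is at least $\frac14p^{\beta(s-1)}$. Summing successively over distinct classes $r_1,\dots,r_d$, all different from $r_0$, we obtain
$$\sum_{r_1,\dots,r_d}\prod_{i=1}^dw(r_i,P'(r_i))\ge\bigl(\tfrac14p^{\beta(s-1)}\bigr)^d.$$
Modulo $p$, the polynomial $P'$ is the product of $(x-r_0)^{k-d}$ and a polynomial of degree less than $d$. Its values at $r_1,\dots,r_d$ therefore determine $h$ modulo $H^{s-1}$. Hence the left hand sides, summed over inequivalent $h$, total at most $\Gamma_s(\alpha)^d$. This proves the first assertion, and the second follows on multiplying over $s$.
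\end{proof}

\begin{lemma}\label{l3.2}
Let $F$ have profile $\beta$, and put $s=(k-2)a$ and $\Delta_i=\beta(s+i)-\beta(s)$. Suppose that, for each $\alpha\in F$, the terms with $|b_{p^s}(\alpha;r)|^2>p^{\beta(s)+\nu}$ contribute at most $\frac18p^{\beta(s)}$ to $G_s(\alpha;\emptyset)$. Then the bound for $\mu_a(F)$ in Lemma \ref{l3.1} may be multiplied by
$$p^{\nu-\Delta_a}\max_{0\le i\le a}p^{2\Delta_i-i}.$$
\end{lemma}

\begin{proof}
Let $\alpha\in F$, and suppose that $\alpha+H^{s+a}$ contains $n$ cosets of $H^s$ meeting $F$. Lemma \ref{l3.1} used the bound $n\ll p^{2\Delta_a}$, which we now improve. Let $Z$ attain $\Gamma_{s+a}(\alpha)$. Give the pair $(r,l)$ the weight $p^{-s}|\hat b(r,l)|^2$ if $r\notin Z\cup\{r_0\}$ and $|\hat b(r,l)|^2\le p^{\beta(s)+\nu}$, and weight $0$ otherwise. The total weight is at most $p^{\beta(s+a)}$. Choose a point $\alpha+p^{-s-a}P\in F$ in each of the $n$ cosets. By \eqref{3.1}, each graph $l\equiv P'(r)\pmod{p^a}$ has weight at least $\frac18p^{\beta(s)}$.

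Modulo $p^a$, the polynomial $P'$ is $(x-r_0)^{k-2}$ times a linear polynomial. Suppose that two chosen points differ by an element of $H^{s+i}$, with $i\ge0$ minimal. Their linear factors then agree for a proportion at most $p^{-i}$ of the $r$, so the intersection of their graphs has weight at most $p^{\beta(s)+\nu-i}$. By Lemma \ref{l3.1}, each chosen point has $O(p^{2\Delta_i})$ such neighbours. Cauchy's inequality yields
$$n^2p^{2\beta(s)}\ll p^{\beta(s+a)}\,n\sum_{i=0}^ap^{2\Delta_i+\beta(s)+\nu-i},$$
and the lemma follows.
\end{proof}

\section{The iterative process}
We first show that most large values are isolated.

\begin{lemma}\label{l4.1}
For each $\eta\in(0,\frac1{10}]$ there is a number $\delta=\delta(\eta)\in(0,\eta]$ with the following property. Let $\theta>0$ be sufficiently small in terms of $\eta$, and $\lambda$ sufficiently large in terms of $\theta$. Assume \eqref{2.1}, and let $p$ be a prime with $\lambda^{\theta/2}\le p\le\lambda^{2\theta}$. Then there is a set $E^\sharp\subseteq E$, with $\mes(E\setminus E^\sharp)\le A\lambda^{-2K}p^{-\delta}$, such that
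\begin{enumerate}
\item[(i)] each coset of $B_{p^{k^2}}$ contains at most $p^\eta$ points of $E^\sharp$;
\item[(ii)] $|b_p(\alpha;r)|\le p^{2/3}$ for all $\alpha\in E^\sharp$ and all $r$;
\item[(iii)] if $\alpha\in E^\sharp$, then $|b_{p^k}(\alpha;r)|>\frac14$ for a proportion at least $p^{-\eta}$ of the classes $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may suppose that $\lambda^2\le X$. Let $\eps$ be small in terms of $k$ and $\eta$, and let $\theta$ be small in terms of $\eps$. Constants occurring in exponents depend only on $k$. Write $\lambda^2=p^\rho$, so that $1/\theta\le\rho\le4/\theta$. Let $s_0$ be the least integer with $p^{s_0}>\min\{X,\lambda^{2K+2}\}$, and take $S=ks_0$. Then $\rho<s_0\le(K+2)\rho$.

By \eqref{2.2}, the points violating (ii) have measure $O(A\lambda^{-2K}p^{1-K/3})$, and $K\ge6$. Next, one has
$$p^{\rho-s}G_s(\alpha;\emptyset)=1+X^{-1}\sum_{\substack{n\ne n'\\ n\equiv n'\ (\mathrm{mod}\ p^s)}}e(\alpha(n)-\alpha(n')).$$
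The frequencies in this sum are distinct, and the sum is empty if $p^s>X$. For $s\ge s_0$, Chebyshev's inequality therefore gives $G_s(\alpha;\emptyset)\le2p^{s-\rho}$ outside a set of measure $O(\lambda^{-2K-2})$. We discard these exceptional sets for $s_0\le s\le S$, together with the points violating (ii). On the rest of $E$ one has $\frac14\le\Gamma_0\le\Gamma_S\le p^S$. It thus splits into $O((\log p)^S)$ sets, each having a profile. We discard those of measure less than $A\lambda^{-2K}p^{-\eps}$, and take $E^\sharp$ to be the union of the others, with $\delta=\eps/2$.

Let $F$ be one of the remaining sets. We claim that
\begin{equation}\label{4.1}
\beta(k^2)=O(\eps).
\end{equation}
Granted this, (i) follows from the first assertion of Lemma \ref{l3.1} with $a=k^2$ and $s\le k^2$. Also (iii) follows by Cauchy's inequality from the bounds $G_0(\alpha;Z)\ge\frac14$ and $G_k(\alpha;Z)\le p^{O(\eps)}$, where $Z$ attains $\Gamma_k(\alpha)$.

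Let $a<s_0$ and $F'\subseteq F$. The function $|b_{p^a}(\,\cdot\,;r)|$ is constant on cosets of $H_{p^a,r}$, and $F'$ occupies a proportion at most $\mu_a(F')p^{-aK}$ of each. Thus \eqref{2.2} gives, for $W>0$,
\begin{equation}\label{4.2}
\int_{F'}p^{-a}\sum_{r:\ |b_{p^a}(\alpha;r)|^2>W}|b_{p^a}(\alpha;r)|^2\,d\alpha\ll A\lambda^{-2K}\mu_a(F')W^{1-K}.
\end{equation}
When $W=\frac18p^{\beta(a)}$, the integrand is at least $W$. Hence
\begin{equation}\label{4.3}
\mes F'\ll A\lambda^{-2K}\mu_a(F')p^{-K\beta(a)}.
\end{equation}
Define $\gamma(a)=(\beta(a)-\eps)/a$, so that $\gamma(a)\ge-2\eps$. Since $K\ge k+2$, it follows from \eqref{4.3} and Lemma \ref{l3.1} that
\begin{equation}\label{4.4}
K\gamma(a)\le\sum_{j=1}^kj\gamma(ja)\quad(a<s_0).
\end{equation}
For $s_0\le a\le S$ we have $\gamma(a)\le1-\rho/a\le1-1/(k(K+2))$. By \eqref{4.4} and downward induction, the last bound holds for all $a\le S$.

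Put $\gamma_n=\max\{\gamma(a):a\le k^{2n}\}$. There is a natural number $n\le2/\eps$ with $\gamma_{n+1}\le\gamma_n+\eps$. Since $\theta$ is small, all the indices involved are less than $s_0$. Choose $a\le k^{2n}$ with $\gamma(a)=\gamma_n$, and call this value $\gamma$. We may suppose that $\gamma>0$. By \eqref{4.4}, one has $\gamma(ja)\ge\gamma-K\eps$ for $j\le k$. Thus
$$\beta(t)\le\gamma t+O(\eps a)\quad(t\le k^2a),\qquad\beta(ja)=\gamma ja+O(\eps a)\quad(j\le k).$$
With $s=(k-2)a$, Lemma \ref{l3.1} now gives $\mu_s(F)\ll p^{K\beta(s)+O(\eps a)}$. By \eqref{4.2} and Markov's inequality, there is a number $\nu=O(\eps a)$ for which the hypothesis of Lemma \ref{l3.2} holds on a subset $F'$ having at least half the measure of $F$. That lemma and \eqref{4.3} yield
$$0\le-\gamma a+(2\gamma-1)_+a+O(\eps a).$$
Hence $\min\{\gamma,1-\gamma\}=O(\eps)$. Since $1-\gamma\gg1$, we obtain $\gamma(k^2)\le\gamma=O(\eps)$, which proves \eqref{4.1}.
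\end{proof}

We now fix $\theta<1/(100k)$, admissible both for $\eta=\frac1{10}$ and for $\eta=\frac14\delta(\frac1{10})$.

\begin{lemma}\label{l4.2}
Take $\eta=\frac1{10}$ in Lemma \ref{l4.1}, and put $\mathcal B=E^\sharp+B_p$. There are sets $Z=Z(\alpha)$, depending only on $\alpha$ modulo $B_{p^k}$, with the following properties. For each $r$, the map $\pi_{p,r}$ is injective modulo $B_p$ on $\{\alpha\in\mathcal B:r\notin Z\}$. On $E^\sharp$ one has $G_0(\alpha;Z)\ge\frac9{16}$. Finally,
\begin{equation}\label{4.5}
\sum_{\alpha'\in E^\sharp\cap(\alpha+B_p)}|b_1(\alpha')|^2\le(1+p^{-1/8})G_1(\alpha;Z),
\end{equation}
and, for $w>0$,
\begin{equation}\label{4.6}
p^{-k}\int_{\mathcal B}(G_1(\alpha;Z)-w)_+\,d\alpha\le p^{-K}\max_r\int(|b_p(\alpha;r)|^2-w)_+\,d\alpha.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z$ consist of those $r$ for which two points of $E^\sharp\cap(\alpha+B_{p^k})$ differ by an element of $H_{p,r}\setminus B_p$. This gives the injectivity, and \eqref{4.6} follows by convexity. Lemma \ref{l2.1} shows that $|Z|\le kp^{1/5}$. Hence by (ii), on $E^\sharp$ one has $G_0(\alpha;Z)^{1/2}\ge(1-kp^{-2/15})|b_1(\alpha)|$. By Weil's bound, the functions $e(h(r))$ with distinct $h\in B_p$ have normalised inner products at most $kp^{-1/2}$ in modulus. The Gram matrix of at most $p^{1/10}$ of them therefore has norm at most $1+kp^{-2/5}$, and \eqref{4.5} follows.
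\end{proof}

Define
\begin{equation}\label{4.7}
\Phi(X,\lambda)=\lambda^{2K}\int(|b_1|^2-1)_+\,d\alpha=\int_1^\infty\phi(X,\lambda w^{1/2})w^{-K}\,dw.
\end{equation}
Then $\phi(X,2\lambda)\le4^K\Phi(X,\lambda)$, and Parseval's identity gives $\Phi(X,\lambda)\le\lambda^{2K-2}$.

\begin{lemma}\label{l4.3}
One has $\phi(X,\lambda)\ll1$. Moreover, when $\lambda$ is large and $\lambda^2\le X$, there exist $Y\le X$ and $\lambda'\in[\lambda^{1/2},\lambda/2]$ with
$$Y/\lambda'^2=(1+O(\lambda^{-c}))X/\lambda^2,\qquad\Phi(X,\lambda)\le\Phi(Y,\lambda')+O(\lambda^{-c}).$$
\end{lemma}

\begin{proof}
Let $A\ge1$ be minimal subject to \eqref{2.1}, so that $\Phi\le A$. Choose a prime $p\in[\lambda^\theta,2\lambda^\theta]$, and put $\vartheta=1+p^{-1/8}$. By \eqref{4.5} and \eqref{4.6},
$$\int_{E^\sharp}(|b_1|^2-1)_+\le p^{-K}\max_r\int(\vartheta|b_p|^2-1)_+=(p\lambda'^2)^{-K}\Phi(Y,\lambda'),$$
where $Y=X/p+O(1)$ and $\lambda'^2=\lambda^2X/(\vartheta p^2Y)$. On splitting according to whether $|b_1|^2\le p^{\delta/2}$, we see that $E\setminus E^\sharp$ contributes $O(Ap^{-\delta/2})$ to $\Phi(X,\lambda)$. This proves the second assertion, but with error term $O(A\lambda^{-c})$.

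Iterate until the parameter $\lambda$ falls below a large constant $\lambda_0$, or $\Phi$ vanishes. We obtain $\Phi\le\lambda_0^{2K}+O(A\lambda_0^{-c})$ for all lengths up to $X$. Hence $A\le4^K\lambda_0^{2K}+\frac12A$, and so $A\ll1$.
\end{proof}

\begin{lemma}\label{l4.4}
Let $\lambda$ be large, and let $p\asymp q$ be distinct primes in $[\lambda^\theta,\lambda^{3\theta/2}]$. After the removal of a set of measure $O(\lambda^{-2K-c})$, the set $E$ has $O(p^{1/5})$ points in each coset of $B_{(pq)^k}$.
\end{lemma}

\begin{proof}
Let $\delta=\delta(\frac1{10})$, and form $E^\sharp$ for the prime $p$ with $\eta=\delta/4$. For $0\le r<p^k$, the condition $|b_{p^k}(\alpha;r)|>\frac14$ says that $\pi_{p^k,r}\alpha$ lies in a set $E_r=E(Y_r,\lambda_r)$, where $\lambda_r\asymp\lambda p^{-k/2}$. Form $E_r^\sharp$ for the prime $q$ with exponent $\frac1{10}$. By (i), the points of $E^\sharp$ mapped into $E_r\setminus E_r^\sharp$ have measure $O(p^{\eta-\delta}\lambda^{-2K})$. By (iii), after we remove a set of measure $O(p^{2\eta-\delta}\lambda^{-2K})$, each point of $E^\sharp$ maps into $E_r^\sharp$ for a proportion at least $\frac12p^{-\eta}$ of the $r$. But $\pi_{p^k,r}$ takes a coset of $B_{(pq)^k}$ into a coset of $B_{q^k}$. For each $r$, therefore, at most $p^\eta q^{1/10}$ points of the coset have this property.
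\end{proof}

\section{Lines of large values}
Our objective in \S\S5--8 is the following estimate.

\begin{theorem}\label{t5}
When $R>0$, $\lambda\ge2$ and $X\ge\lambda^{20K}$, one has
$$(\log\lambda)^R\phi(X,\lambda)\ll_R(\log X)^{R/4}.$$
\end{theorem}

Implicit constants may now depend on $R$. Fix $X_0$. Among the admissible pairs with $X\le X_0$, choose $(X,\lambda)$ at which the left hand side is at least half its supremum, and write $\phi=\phi(X,\lambda)$. In view of Lemma \ref{l4.3}, it suffices to derive a contradiction from the hypotheses
\begin{equation}\label{5.1}
\log\lambda\ge C_1(\log X)^{1/4},\qquad\phi\ge(\log\lambda)^{-R},
\end{equation}
where $C_1$ is a sufficiently large constant. In particular, $\lambda$ is large. Our choice ensures that
\begin{equation}\label{5.2}
\phi(Y,\lambda')\ll\phi\qquad(\lambda'\ge\lambda^{1/2},\ \lambda'^{20K}\le Y\le X).
\end{equation}

By Chebyshev's estimates there is a number $Q\in[\lambda^\theta,2\lambda^\theta]$ such that the set $\P$ of primes in $[Q,Q+Q^{9/10}]$ has at least $Q^{4/5}$ elements. Put
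$$L=\log Q,\quad\tau=Q^{-1/20},\quad N=\lfloor X/Q\rfloor,\quad\lambda_1=\lambda Q^{-1/2},\quad\mu=\phi\lambda_1^{-2K}.$$
Divide $\T^k$ into a grid of half-open cubes of side $N^{-k-1}$. Let $\V_0$ be the union of those that meet $E(N,\lambda_1/4)$, so that $\V_0\subseteq E(N,\lambda_1/8)$. We work in $\Omega=\T^k\times[0,1)$, and write its points as $v=(z,x)$ with $z\in[0,1)^k$. By \eqref{5.2}, the set $\V=\V_0\times[0,1)$ has measure $O(\mu)$. A set is \emph{negligible} if it has measure $O(Q^{-c}\mu)$. By \eqref{5.1}, a set of measure $O(\lambda_1^{-2K-c})$ is negligible.

Let $p\in\P$ and $u\in\Z^k$. The \emph{$p$-line} through $v$ with \emph{lift} $u$ is the set of $p$ points
$$(T_a(z+u),\,x+a)\qquad(a\in p^{-1}\Z,\ 0\le x+a<1).$$
It depends only on $u$ modulo $\Lambda_p$. By Lemma \ref{l2.1}, distinct $p$-lines share at most $k-1$ points.

Suppose that $v$ and $v'=(z',x')$ lie on a $q$-line, where $q\ne p$, and put $a=x'-x$. Then $\omega=T_az-z'$ lies in $q^{-k}\Z^k$. The $p$-lines through $v$ and $v'$ with lifts $u$ and $u'$ are called \emph{parallel} if
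\begin{equation}\label{5.3}
u'\equiv T_au+\omega\pmod{\Lambda_p}.
\end{equation}
This is an equivalence relation along the $q$-line. Given a $p$-line and a $q$-line through $v$, the Chinese Remainder Theorem supplies a common lift $u$. Letting $a$ run over $(pq)^{-1}\Z$, we obtain the \emph{plane} that they span. It is a grid formed from the parallels to either line through the points of the other.

A \emph{$d$-cluster} is a set $\{(\pi_{d,r}\alpha,x_0+r/d):0\le r<d,\ \alpha\in\mathcal C\}$, where $0\le x_0<1/d$ and $\mathcal C$ is a coset of $B_{d^k}$. The $d$-clusters partition $\Omega$, and when $p\mid d$ each $p$-line lies in one of them. The points of a cluster with given $x$ have $z$ in a single coset of $B_{d^k}$. The maps $(z,x)\mapsto(T_a(z+u),x+a)$ preserve measure. Thus inequalities between numbers of points that hold in every cluster imply the same inequalities between measures.

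Let $\mathcal W_p$ consist of the $v\in\V$ for which $z+B_{p^k}$ contains at most $2p^{1/10}$ points of $\V_0$. Call a $p$-line \emph{rich} if it contains at least $\tau p$ points of $\mathcal W_p$. Let $\X_p$ consist of the points of $\V$ that lie outside $\mathcal W_p$ or on two rich $p$-lines. If $v\in\V\setminus\X_p$ lies on a rich $p$-line, denote that line by $\ell_p(v)$ and its lift by $u_p(v)$, and put
$$[v]_p=\ell_p(v)\cap(\V\setminus\X_p),\qquad D_p(v)=|[v]_p|/p.$$
Otherwise put $D_p(v)=0$. Two sets $[v]_p$, which we call \emph{$p$-classes}, are either equal or disjoint.

\begin{lemma}\label{l5.2}
Each set $\X_p$ is negligible. The family $(u_p(v))_{p\in\P}$ takes $X^{O(1)}$ values as $v$ varies.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l4.1} to $E(N,\lambda_1/8)$. In a coset of $B_{p^k}$ with more than $2p^{1/10}$ points of $\V_0$, at least half of these points are exceptional. Thus $\V\setminus\mathcal W_p$ is negligible. Suppose that a $p$-cluster contains $n\le2p^{11/10}$ points of $\mathcal W_p$ and $J$ rich lines, with $I\ge J\tau p$ incidences between them. Cauchy's inequality gives $I^2\le n(I+kJ^2)$, whence $I\le2n$. So the number of points on two rich lines is at most $kJ^2\ll nQ^{-4/5}$. This proves the first assertion.

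The lift $u_p(v)$ is determined by $\lfloor px\rfloor$ and by which of the points $T_{t/p}(z+u)+h$ lie in $\V_0$, where $|t|<p$, $0\le u_j<p^k$ and $h\in B_{p^k}$. For all $p\in\P$ together, these data depend only on the position of $(z,x)$ relative to $X^{O(1)}$ hyperplanes in $\R^{k+1}$.
\end{proof}

\begin{lemma}\label{l5.3}
There is a constant $c_1>0$ such that, for each $p\in\P$, the set $\D_p=\{v:D_p(v)\ge c_1\}$ has measure $\gg\mu$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l4.2} to $E$, and let $W$ be a large constant. A coset of $B_p$ contains at most $2G_1(\alpha;Z)$ points of $E^\sharp$. By \eqref{4.6}, the points of $E^\sharp$ with $G_1>W$ therefore have measure at most
$$4p^{-K}\max_r\int_{W/2}^\infty\mes\{|b_p(\,\cdot\,;r)|^2>w\}\,dw\ll(W^{1-K}+Q^{-1})\mes E.$$
Here we use \eqref{5.2} for $w\le Q^{1/2}$, and Lemma \ref{l4.3} otherwise. Hence the set $\mathcal B'$ of $\alpha\in\mathcal B$ with $G_1\le W$ has measure $\gg p^k\mes E$.

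For $\alpha\in\mathcal B'$ and $0\le x_0<1/p$, consider the line $\{(\pi_{p,r}\alpha,x_0+r/p):0\le r<p\}$. Mark the points with $r\notin Z$ and $|b_p(\alpha;r)|>\frac12$. Since $G_0\ge\frac9{16}$ somewhere on $\alpha+B_p$, Cauchy's inequality shows that at least $p/(16W)$ points are marked. By the injectivity in Lemma \ref{l4.2}, no point is marked on two lines, and the marked points have measure $\gg p^{K-k}\mes\mathcal B'\gg\mu$.

At a marked point, a Weyl sum of length $N+O(NQ^{-1/10})$ exceeds $\frac25\lambda_1N^{1/2}$ in modulus. Apply Lemma \ref{l4.3} to the difference between this sum and $f(z;N)$. It shows that the marked points outside $\V$ form a negligible set. So do those in $\X_p$. The lines that lose half their marked points in these ways thus carry a negligible set of marked points, and we may take $c_1=1/(32W)$.
\end{proof}

\begin{lemma}\label{l5.4}
For distinct $p,q\in\P$ there is a negligible set $\X_{p,q}$ with the following property. If $v,w\notin\X_{p,q}$ lie in one $p$-class, and $D_p(v)$, $D_q(v)$, $D_q(w)$ are all at least $\tau$, then $\ell_q(v)$ and $\ell_q(w)$ are parallel.
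\end{lemma}

\begin{proof}
Call a $q$-class a \emph{column} if it has at least $\tau q$ points, and at least half of them survive the removal made when Lemma \ref{l4.4} is applied to $E(N,\lambda_1/8)$. The other $q$-classes of this size have negligible union, and we place them in $\X_{p,q}$. Suppose that a $pq$-cluster contains $n$ points of $\V$ and $J$ columns. Then $J\le n/(\tau q)$ and $J\ll p^{6/5}/\tau$.

Suppose that points $v$ and $v'$ of two columns lie on a $p$-line, and that the columns are not parallel there. Let $u,u'$ be their lifts, and put $a=x'-x$. Then $\Delta=z'+u'-T_a(z+u)$ lies in $\Z_q^k\setminus\Lambda_q$. If the point of the second column with last coordinate $x'+t/q$ shares a $p$-line with a point of the first, then $T_{t/q}\Delta\in\Z_q^k$. The latter point is determined by its last coordinate modulo $1/p$. By Lemma \ref{l2.1}, the cluster thus contains at most $kJ^2\ll nQ^{1/5}\tau^{-2}$ such non-parallel ordered pairs of points.

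In each $p$-class with at least $\tau p$ points, retain a largest family of points with parallel columns. Place the other points that lie in columns in $\X_{p,q}$. If there are $n'$ of these, then the class contains at least $n'^2$ non-parallel ordered pairs. There are at most $n/(\tau p)$ such classes in the cluster, so Cauchy's inequality gives $\sum n'\ll nQ^{-1/4}$.
\end{proof}

We introduce the weights
$$\psi_p(v)=L^{-1}\log\max\{1,D_p(v)/\tau\}.$$
Then $0\le\psi_p\le\frac1{20}$, and $\psi_p\ge\frac1{21}$ on $\D_p$. These weights vary slowly along $q$-lines.

\begin{lemma}\label{l5.5}
Let $p,q\in\P$ be distinct. Choose $v$ uniformly in $\D_q$, and then $v'$ uniformly in $[v]_q$. Then for $s\ge0$,
$$\Pr\bigl(L|\psi_p(v)-\psi_p(v')|>s\bigr)\ll e^{-s}+Q^{-c}.$$
\end{lemma}

\begin{proof}
Fix $t$ modulo $q$. For $w\in\D_q$, let $w'$ be the point of $\ell_q(w)$ whose last coordinate exceeds that of $w$ by $t/q$ modulo $1$. Consider those $w$ with $w'\in[w]_q$. On this set the map $w\mapsto w'$ is injective and preserves measure. Call $w$ \emph{good} if also $w\notin\X_{p,q}$ and $w'\notin\X_p$. This excludes only a negligible set.

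Take a $p$-class with $Dp$ points, where $D>e^s\tau$. By Lemma \ref{l5.4}, the $q$-lines of its good points lie in one plane. The images of these points thus lie on one $p$-line. If there are at least $e^{-s}Dp$ of them, then this line is rich, and $D_p(w')\ge e^{-s}D$ for each. Consequently the good $w$ with $L(\psi_p(w)-\psi_p(w'))>s$ occupy a proportion at most $e^{-s}$ of every $p$-class. Average over $t$, and use the bounds $|[v]_q|\ge c_1q$ and $\mes\D_q\gg\mes\V$, together with the symmetry between $v$ and $v'$.
\end{proof}

\section{The conditioning process}
We now show that one may condition on about $L^3$ lifts without destroying the lines. Let $m$ be a natural number. Choose $v$ uniformly in $\V$, and $p_1,\dots,p_m,q$ uniformly in $\P$, all independently. Given these, choose independent variables $\chi_i\in\{0,1\}$ with $\Pr(\chi_i=1)=\psi_{p_i}(v)^2$. Put $\Y=(p_i,\chi_i)_{i\le m}$. We consider only outcomes in which $\chi_i=1$ implies $\psi_{p_i}(v)>0$.

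Let $v\in\D_q$. The \emph{block} of $(v,\Y,q)$ consists of those $w\in[v]_q$ such that, whenever $\chi_i=1$, one has $\psi_{p_i}(w)>0$ and $\ell_{p_i}(w)$ is parallel to $\ell_{p_i}(v)$. No condition is imposed when $p_i=q$. Let $\varpi$ be the conditional probability of $v$, given $\Y$, $q$ and the block. Call the triple \emph{diffuse} if $v\in\D_q$ and $\varpi\le Q^{-19/20}$.

We write $\mathbb H$ for Shannon entropy and $\mathbb I$ for mutual information.

\begin{lemma}\label{l6.1}
The probability that $v\in\D_q$ but the triple is not diffuse is $O(L^{-1}+mL^{-3})$.
\end{lemma}

\begin{proof}
Condition on $q$ and on a class $\mathcal K=[v]_q\subseteq\D_q$, on which $v$ is then uniform. Let $W_i$ record $p_i$, $\chi_i$ and, if $\chi_i=1$, the parallel class of $\ell_{p_i}(v)$. Given $v$, the $W_i$ are independent and identically distributed. Therefore
\begin{equation}\label{6.1}
\E\log(|\mathcal K|\varpi)=\mathbb I(v;W_1,\dots,W_m)\le m\,\mathbb I(v;W_1).
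\end{equation}

Fix $p_1=p$. The case $p=q$ contributes nothing. Otherwise, let $V=v$ if $v\in\X_{q,p}$, and let $V$ be a fixed symbol if not. By Lemma \ref{l5.4}, the variable $W_1$ is a function of $\chi_1$ and $V$. Hence $\mathbb I(v;W_1)\le\mathbb I(v;\chi_1)+\mathbb H(V)$. Here $\mathbb H(V)\le(1+\log q)\Pr(v\in\X_{q,p})$, which is $O(Q^{-c})$ on average over $\mathcal K$.

For any $b\in(0,\frac12]$, the information $\mathbb I(v;\chi_1)$ is at most the mean relative entropy of the Bernoulli law with parameter $\psi_p(v)^2$ from that with parameter $b^2$. The inequality $\log y\le y-1$ thus gives
$$\mathbb I(v;\chi_1)\le\E_v\frac{(\psi_p(v)^2-b^2)^2}{b^2(1-b^2)}.$$
Take $b=\psi_p(v')+L^{-1}$, where $v'\in\mathcal K$. The fraction is then
$$O\bigl(L^{-2}(1+L|\psi_p(v)-\psi_p(v')|)^4\bigr).$$
By Lemma \ref{l5.5}, its average over $v$, $v'$ and $\mathcal K$ is $O(L^{-2})$.

It follows that \eqref{6.1} is $O(mL^{-2})$ on average. The negative part of $\log(|\mathcal K|\varpi)$ has mean at most $1$, since a block has at most $|\mathcal K|$ points. As $|\mathcal K|\ge c_1Q$, Markov's inequality completes the proof.
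\end{proof}

A \emph{core} is a non-empty set $\G$ of triples with the following property. Whenever $(v,\Y,q)\in\G$, one has $(v,\Y,q')\in\G$ for at least $Q^{-1/20}|\P|$ primes $q'$, and $(w,\Y,q)\in\G$ for at least $Q^{9/10}$ points $w$ of the block.

\begin{lemma}\label{l6.2}
Any set of diffuse triples with probability at least $3Q^{-1/20}$ contains a core.
\end{lemma}

\begin{proof}
Repeatedly delete all triples that violate either condition. Each pair $(v,\Y)$, and each block, is emptied at most once. This removes conditional probability at most $Q^{-1/20}$. Thus a set of positive probability survives all the rounds. Each condition involves only finitely many triples, so the survivors form a core.
\end{proof}

\section{An auxiliary estimate of major arc type}
Fix a constant $C$. Let $\mathfrak E$ be the set of $z\in\T^k$ of the form $\xi+\rho$, where $\xi\in\R^k$, the vector $\rho\in\Q^k$ has least common denominator $M\le N^C$, and
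\begin{equation}\label{7.1}
\frac1M\sum_{b=1}^M\int_0^1|f(T_a\xi+T_b\rho;N)|^2\,da\ge3N.
\end{equation}
In this section $\eps$ denotes an arbitrarily small positive number.

\begin{lemma}\label{l7.1}
One has $\mes\mathfrak E\ll_CN^{-1/5}$.
\end{lemma}

\begin{proof}
Combine the two linear coefficients into one variable $\zeta\in\T$. Regard the remaining coefficients as $\xi\in\R^{k-1}$ and $\rho\in(\Q/\Z)^{k-1}$. For $1\le h<N$, put
$$c_\rho(h)=\frac1M\sum_{b=1}^Me(\rho(b+h)-\rho(b)),\qquad I_\xi(h)=\frac1N\int_0^{N-h}e(\xi(t+h)-\xi(t))\,dt,$$
and $a_h=c_\rho(h)I_\xi(h)$. Expanding the square in \eqref{7.1} gives
\begin{equation}\label{7.2}
\Bigl|\sum_{1\le h<N}a_he(\zeta h)\Bigr|\ge1.
\end{equation}
It suffices to sum over $\rho$ the measure of the set of $(\zeta,\xi)$ satisfying \eqref{7.2}.

Suppose first that $k\ge4$, and put $K'=\frac12k(k-1)$ and $w=K'+\frac52$. We use two classical facts about polynomials of degree at most $k-1$. The $w$th powers of the moduli of the normalised complete sums are summable over $(\Q/\Z)^{k-1}$, since $w>K'+2$ (Hua \cite{Hua}; see \cite[Theorem 2.4]{ACK}). The $w$th power of the modulus of $\int_0^1e(\alpha(t))\,dt$ is integrable over $\R^{k-1}$, since $w>K'+1$ (see \cite[Theorem 1.3]{ACK}).

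On non-constant coefficients, differencing with step $h$ acts as $h$ times an integral triangular matrix of determinant $k!$. Therefore $\int|I_\xi(h)|^w\,d\xi\ll h^{1-k}N^{-K'}$. If two vectors $\rho$ with $(h,M)=d$ have the same image, then their difference is annihilated by $k!h$, and hence by $k!d$. So the sum of $|c_\rho(h)|^w$ over such $\rho$ is $O(d^{k-1})$. Since $\sum_{h<N}(h,M)/h\ll N^\eps$, H\"older's inequality and \eqref{7.2} give
$$1\ll N^\eps\sum_{h<N}\bigl(h/(h,M)\bigr)^{w-1}|a_h|^w.$$
Consequently
$$\mes\mathfrak E\ll N^{\eps-K'}\sum_{h<N}\sum_{d\mid h}(h/d)^{w-k}\ll N^{7/2-k+\eps}.$$

Now let $k=3$, and put $\Theta=1+N^2|\xi_2|+N^3|\xi_3|$. The set $\{\xi:\Theta\le y\}$ has measure $O(y^2N^{-5})$. The usual bounds for quadratic sums and integrals give $|c_\rho(h)|^2\ll(h,M)/M$ and $|I_\xi(h)|^2\ll N/(h\Theta)$. Hence
\begin{equation}\label{7.3}
\sum_h|a_h|^2\ll N^{1+\eps}(M\Theta)^{-1}.
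\end{equation}
In particular, \eqref{7.2} forces $M\Theta\ll N^{2+\eps}$. By Parseval's identity in $\zeta$ and integration over $\xi$, each $\rho$ contributes $O(N^{\eps-2}M^{-2})$. Let $D$ be the denominator of $\rho_3$. For each $M$ there are $O(MN^{3/2+\eps})$ vectors $\rho$ with $D\le N^{3/2}$, and these contribute $O(N^{\eps-1/2})$ in all.

For the remaining $\rho$, we use the identity
$$\rho(b+h)-\rho(b)=3\rho_3h(b+\tfrac12h)^2+2\rho_2h(b+\tfrac12h)+\tfrac14\rho_3h^3.$$
Let $y=2n+1$ be coprime to $M$. The map $(\rho_2,\rho_3)\mapsto(y\rho_2,y^2\rho_3)$ permutes the vectors with given $M$ and $D$. The identity shows that it multiplies $c_\rho(h)$ by $e((n^2+n)\rho_3h^3)$. We may therefore average over all $n$ modulo $M$, at the cost of a factor $N^\eps$. The averaged fourth moment in $\zeta$ of the sum in \eqref{7.2} is
$$\ll\sum_{h_1+h_2=h_3+h_4}|a_{h_1}a_{h_2}|^2\Bigl(\frac{(\Delta,D)}D\Bigr)^{1/2},\qquad\Delta=3(h_1+h_2)(h_3-h_1)(h_3-h_2).$$
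For fixed $h_1$ and $h_2$, Cauchy's inequality shows that the last factor has sum $O(1+N^{3/2+\eps}D^{-1/2})=O(N^{3/4+\eps})$. By \eqref{7.3}, the moment is $O(N^{11/4+\eps}(M\Theta)^{-2})$. Integrate over $\xi$, and sum over at most $M^2$ vectors $\rho$ for each $M\ll N^{2+\eps}$. The result is $O(N^{\eps-1/4})$.
\end{proof}

\section{Rational structure}
Let $\epsilon$ be a small positive constant depending on $k$ and $R$, and take $m=\lfloor\epsilon L^3\rfloor$. Let $C_2$ be a large constant depending only on $k$. When $C_1$ is large enough, \eqref{5.1} gives
\begin{equation}\label{8.1}
Q^{\epsilon^2m}>X^{10C_2}.
\end{equation}
This inequality is the reason for the exponent $\frac14$.

Say that rational numbers $\kappa_3,\dots,\kappa_k$ \emph{fit} the index $i$ if $\chi_i=1$ and
$$u_{p_i}(v)_j-\kappa_j\in p_i^{j-2}\Z_{p_i}\quad(3\le j\le k).$$
Call $(v,\Y)$ \emph{ample} if the $p_i$ are distinct and at least $\epsilon m$ of the $\chi_i$ equal $1$. Call it \emph{rational} if, in addition, some such numbers fit all but at most $\epsilon^2m$ of the indices with $\chi_i=1$, and have moduli and least common denominator $M$ at most $X^{C_2}$. By \eqref{8.1}, these numbers are unique.

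\begin{lemma}\label{l8.1}
The probability that $v\in\D_q$ but $(v,\Y)$ is not rational is $O(\epsilon)$.
\end{lemma}

\begin{proof}
Let $h(v)$ be the proportion of primes $q\in\P$ with $v\in\D_q$. Then $\Pr(\chi_i=1\mid v)\ge h(v)/441$. Points with $h(v)<1000\epsilon$ contribute $O(\epsilon)$. For the others, $(v,\Y)$ is ample with probability $1-o(1)$. By Lemmata \ref{l6.1} and \ref{l6.2}, it now suffices to show that an ample pair $(v,\Y)$ occurring in a core is rational.

Starting from $v$, take $n\ll L^3$ steps in the core with $\Y$ fixed. At each step, move to a different point of a block whose prime is new and is not one of the $p_i$. There are at least $\frac12Q^{3/4}$ choices of prime at each step, so at least $Q^{n/2}$ different sets of primes arise. The total displacement $a$ of the last coordinate has denominator equal to the product of the primes used. By Lemma \ref{l5.2}, we may thus choose $n$ with $Q^n=X^{O(1)}$ so that two walks, with displacements $a\ne a'$, end at points having the same lifts.

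By iterating \eqref{5.3}, we obtain
$$(T_a-T_{a'})u_p(v)\equiv\omega'-\omega\pmod{\Lambda_p}\qquad(p=p_i,\ \chi_i=1).$$
Here $\omega=T_az-z^*$, where the first walk ends at $(z^*,x+a)$, and $\omega'$ is defined similarly. The quantities $a,a',\omega,\omega'$ are bounded and rational. Their denominators are $X^{O(1)}$ and prime to the $p_i$.

The coordinates $2,\dots,k-1$ of the equation $(T_a-T_{a'})\kappa=\omega'-\omega$ form a triangular system in $\kappa_3,\dots,\kappa_k$, with diagonal entries $j(a-a')$. Its solution has size and denominator $X^{O(1)}$. By downward induction on $j$, this solution fits each index with $\chi_i=1$ for which $p_i$ does not divide the numerator of $a-a'$. By \eqref{8.1}, there are at most $\epsilon^2m$ exceptions.
\end{proof}

The cycles leave undetermined the last digit of each coordinate of the lifts. For a rational pair, put $\kappa_1=0$. Choose $\kappa_2\in M^{-1}\Z$ so that the second coordinate of $T_{-x}(z+\kappa)$ lies in $[0,1/M)$. When $\kappa$ fits $i$, let $\sigma_i$ be the class of $u_{p_i}(v)-\kappa$ modulo $\Lambda_{p_i}$. In all other cases, let $\sigma_i$ be a fixed symbol. Write $\Y'$ and $\sigma'$ for the first $m-1$ entries of $\Y$ and $\sigma$.

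We now take $q=p_m$, so that $(v,\Y',q)$ is distributed as in \S6 with $m-1$ in place of $m$. We take the constant $C$ defining $\mathfrak E$ to be large in terms of $k$.

\begin{lemma}\label{l8.2}
There are a function $\sigma^*$ and a core of triples $(v,\Y',q)$ with the following property. For each triple of the core, with $p_m=q$ and $\chi_m=1$, the pair $(v,\Y)$ is rational, $\kappa$ fits $m$, one has $z\notin\mathfrak E$, and $\sigma_m=\sigma^*(\Y',\sigma',q)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l5.3}, the event that $v\in\D_q$ and $\chi_m=1$ has probability $\gg1$, independently of $\epsilon$. We remove from it several events of small probability.

The triple fails to be diffuse with probability $O(\epsilon)$. Let $g(v)$ be the conditional probability that $(v,\Y)$ is not rational. Lemma \ref{l8.1} says that $\E(gh)\ll\epsilon$, so the non-rational pairs account for probability at most $\E\min\{g,h\}\ll\epsilon^{1/2}$. By symmetry among the indices, the rational pairs for which $\chi_m=1$ but $\kappa$ does not fit $m$ account for at most $\epsilon^2$. Since $N\ge\lambda^{19K}$, Lemma \ref{l7.1} shows that $z\in\mathfrak E$ with probability $o(1)$.

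Given $\Y$, the vector $\sigma$ takes $X^{O(1)}$ values, by Lemma \ref{l5.2}. Symmetry, the chain rule and \eqref{8.1} give
$$\mathbb H(\sigma_m\mid\Y,\sigma')\le m^{-1}\mathbb H(\sigma\mid\Y)\ll\epsilon^2L.$$
Outside an event of probability $O(\epsilon^2)$, therefore, $\sigma_m$ is one of at most $Q^{1/30}$ values having conditional probability at least $Q^{-1/30}$. For each $(\Y,\sigma')$, let $\sigma^*$ be the most likely of these values within the remaining event. We obtain a set of diffuse triples with probability $\gg Q^{-1/30}$, to which Lemma \ref{l6.2} applies.
\end{proof}

Fix a pair $(v_0,\Y')$ in this core, and consider the points reached from $v_0$ by steps within the core. Let $M$ and $\kappa^0$ belong to $v_0=(z_0,x_0)$, and put $\xi=z_0+\kappa^0$. Let $\mathbf e_j$ be the $j$th coordinate vector. For $a\in\R$, $b\in\Z/M\Z$ and $\zeta\in\T$, put
$$P(a,b,\zeta)=T_a\xi-T_b\kappa^0+\zeta\mathbf e_1\in\T^k.$$

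\begin{lemma}\label{l8.3}
There are integers $c_q$ with the following property. Along any such walk, one has $z=P(a,b,\zeta)$ and $a=x-x_0$, where the parameters start at $(0,0,0)$, and a step with displacement $t/q$ adds $(t/q,\,t\bar q,\,c_qt/q)$ to them. Here $q\nmid M$, and $\bar q$ is the inverse of $q$ modulo $M$.
\end{lemma}

\begin{proof}
By \eqref{8.1}, the vector $\kappa$ at a point $v$ does not depend on $q$. Consider a step from $v$ to $v'\ne v$ with displacement $t/q$. Let $\kappa'$ and $M'$ belong to $v'$, and define $\kappa^*$ by $z'+\kappa^*=T_{t/q}(z+\kappa)$. If $\kappa$ fits $i<m$ and $p=p_i$, then \eqref{5.3} gives
\begin{equation}\label{8.2}
u_p(v')-\kappa^*\equiv T_{t/q}(u_p(v)-\kappa)\equiv u_p(v)-\kappa\pmod{\Lambda_p}.
\end{equation}
The second congruence holds because the $j$th coordinate of $u_p(v)-\kappa$ is divisible by $p^{j-2}$ for $j\ge2$. Thus for $j\ge3$, the numerator of $\kappa_j^*-\kappa_j'$ is divisible by at least $\epsilon^2m$ of the $p_i$. It is therefore zero, by \eqref{8.1}.

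Put $s=u_q(v)-\kappa$. Since $\kappa$ fits $m$, one has $q\nmid M$ and $s_j\in q^{j-2}M^{-1}\Z$ for $j\ge2$. As $v$ and $v'$ have the same $q$-line, we may take $u_q(v')=\kappa^*+T_{t/q}s$. Hence $\kappa_j^*\in M^{-1}\Z$ for $j\ge2$. So $M'\mid M$, and $M'=M$ by symmetry. The normalisation of the second coordinate now gives $\kappa_2^*=\kappa_2'$. By \eqref{8.2} and symmetry, $\sigma'$ is unchanged by the step. Consequently $\sigma_m$ depends only on $q$, at all the points reached.

In particular, $(T_{t/q}s)_i\equiv s_i\pmod{q^{i-1}}$ for $i\ge2$. Suppose that $j\ge3$ is maximal with $q^{j-1}\nmid s_j$. Taking $i=j-1$ gives $jts_j/q\equiv0\pmod{q^{j-2}}$, a contradiction. Thus $q^{j-1}\mid s_j$ for all $j\ge3$. Choose $c_q\equiv2s_2\pmod q$. On considering denominators at $q$ and at the other primes separately, we find that
$$T_{t/q}s\equiv-T_{t\bar q}\kappa+(c_qt/q)\mathbf e_1\pmod{\Z^k}.$$
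Therefore
$$z'\equiv T_{t/q}(z+\kappa)-T_{t\bar q}\kappa+(c_qt/q)\mathbf e_1\pmod{\Z^k}.$$
In the coordinates $j\ge2$, moreover, one has $z'+\kappa'=T_{t/q}(z+\kappa)$, and $\kappa'\equiv T_{t\bar q}\kappa$ modulo $1$. Since every $T_a$ fixes $\mathbf e_1$, the lemma follows by induction along the walk.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t5}]
Map each triple of parameters reached in Lemma \ref{l8.3} to $((a-b)/M,\zeta)\in\T^2$, and let $U$ be the image. Steps with prime $q$ act on $U$ as translations by elements of a subgroup $\mathcal C_q$ of order $q$. This subgroup projects injectively to the first coordinate. For the primes not used, choose any such subgroup. Let $\mathcal A$ be the average over $q\in\P$ of the operators of averaging over $\mathcal C_q$.

Put $\varsigma=Q^{-1/5}$ and $\delta_0=X^{-2C_2-k-2}$, and define $F=(1-\operatorname{dist}(\,\cdot\,,U)/\delta_0)_+$. The definition of a core shows that $\mathcal AF\ge\varsigma F$ pointwise. Also $\|F\|_2^2\gg\delta_0^2$. Since $F$ is Lipschitz, the frequencies $\mathbf n$ with $|\mathbf n|>\delta_0^{-3}$ contribute $O(\delta_0^4)$ to $\|F\|_2^2$.

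The multiplier of $\mathcal A$ at $\mathbf n\in\Z^2$ is the proportion of $q$ for which $\mathbf n$ annihilates $\mathcal C_q$. Call a primitive vector of length at most $\delta_0^{-3}$ \emph{popular} if this proportion is at least $\varsigma/3$. Two independent vectors annihilate the same $\mathcal C_q$ only if $q$ divides their determinant, and this happens for $O(\log X)=O(L^4)$ primes. By inclusion and exclusion, there are $O(1/\varsigma)$ popular vectors. The vector $(1,0)$ is not among them. At a non-zero $\mathbf n$ of length at most $\delta_0^{-3}$ that is not a multiple of a popular vector, the multiplier is at most $\varsigma/2$.

The zero frequency and the multiples of popular vectors thus carry mass $\gg\varsigma\|F\|_2^2$. Hence there is a primitive vector $(n_1,n_2)$, with $1\le n_2\le\delta_0^{-3}$, whose multiples carry mass $\gg\varsigma^2\|F\|_2^2$. Projection onto these frequencies is averaging over the subgroup $\{(n_2\vartheta,-n_1\vartheta):\vartheta\in\T\}$. By Cauchy's inequality, $F$ is positive on a proportion $\gg\varsigma^2$ of some coset. Move this coset by at most $\delta_0$ so that it passes through a point of $U$, and let that point have parameters $(a_1,b_1,\zeta_1)$.

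Replace $\xi$ by $T_{a_1}\xi+\zeta_1\mathbf e_1$ and $\kappa^0$ by $T_{b_1}\kappa^0$, and translate the parameters accordingly. Then $\xi-\kappa^0\notin\mathfrak E$, by Lemma \ref{l8.2}. Moreover, $(n_2\vartheta,-n_1\vartheta)$ lies within $2\delta_0$ of $U$ for a set of $\vartheta$ having measure $\gg\varsigma^2$. Put
$$M_1=2Mn_2,\qquad\xi'=\xi-(n_1/M_1)\mathbf e_2,\qquad\rho=-\kappa^0+(n_1/M_1)\mathbf e_2.$$
When $a$ is uniform on $[0,1)$ and $b$ is uniform modulo $M_1$, the number $\vartheta=(a-b)/(Mn_2)$ is uniform on $\T$, and
$$T_a\xi'+T_b\rho=P(a,b,-n_1\vartheta).$$
Suppose that $(n_2\vartheta,-n_1\vartheta)$ is within $2\delta_0$ of the image of $(a',b',\zeta')$. Then $b\equiv b'+n\pmod M$ and $a=a'+n+O(M\delta_0)$, for an integer $n=O(1)$. So $T_a\xi'+T_b\rho$ is within $O(X^{-k-2})$ of $T_nz$, for some $z\in\V_0$. Hence $|f(T_a\xi'+T_b\rho;N)|\gg\lambda_1N^{1/2}$.

For $\xi'$ and $\rho$, the left hand side of \eqref{7.1} is therefore $\gg\varsigma^2\lambda_1^2N$, which exceeds $3N$. Since $M_1=X^{O(1)}$ and $X\le N^2$, it follows that $\xi-\kappa^0=\xi'+\rho\in\mathfrak E$. This is the required contradiction.
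\end{proof}

\section{The proofs of the main theorems}
\begin{proof}[The proof of Theorem \ref{t2}]
The first bound is contained in Lemma \ref{l4.3}. For the second, put $\Delta=X/\lambda^2$, which we may suppose to be large. If $\lambda\le2\Delta^{1/(50K)}$, then Theorem \ref{t5} applies. Otherwise, start from $(X,\lambda/2)$ and iterate Lemma \ref{l4.3} until the first pair $(Y,\lambda')$ with $\lambda'\le\Delta^{1/(50K)}$. Then
$$\lambda'\ge\Delta^{1/(100K)},\qquad Y/\lambda'^2\asymp\Delta,\qquad\phi(X,\lambda)\ll\Phi(Y,\lambda')+\Delta^{-c}.$$
In the formula \eqref{4.7} for $\Phi(Y,\lambda')$, apply Theorem \ref{t5} with exponent $2R$ when $w\le\lambda'^2$, and Lemma \ref{l4.3} otherwise. Since $\log Y\asymp\log\lambda'\asymp\log\Delta$, we obtain $\Phi(Y,\lambda')\ll(\log\Delta)^{-R}$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
We may take $X$ to be an integer. By translation invariance and orthogonality,
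$$J_{s,k}(X)=\int|f(\alpha;X)|^{2s}\,d\alpha=2sX^s\int_0^{X^{1/2}}\phi(X,\lambda)\lambda^{2s-2K}\,\frac{d\lambda}\lambda.$$
The range $\lambda\le2$ contributes $O(X^s)$. When $s\ne K$, the bound $\phi\ll1$ gives the desired conclusion. When $s=K$, write $t=\log\lambda$ and apply Theorem \ref{t2} with $R=2$. The last integral is then
$$\ll1+\int_0^{\frac12\log X}\Bigl(\min\{1,t^{-2}(\log X)^{1/2}\}+(\log(2X)-2t)^{-2}\Bigr)\,dt\ll(\log X)^{1/4}.\qedhere$$
\end{proof}

\end{document}
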